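\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Bergman kernels, heat kernels and a dimension-free partial $C^0$ estimate for K\"ahler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

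\begin{abstract}
We prove that along any polarized K\"ahler-Ricci flow, the Bergman kernel of level $k$ is at most $e^{-\cN}$, where $\cN$ is the pointed Nash entropy at scale $1/k$. Where the entropy is almost constant, and for $k$ divisible by a bounded integer, this bound is almost attained and the Berezin measure almost coincides with the conjugate heat kernel. The errors are explicit and depend neither on the curvature nor on the dimension. As an application, the partial $C^0$ estimate holds with constants that depend on Perelman's entropy alone, uniformly in all dimensions. The results also apply to metrics with a lower Ricci bound. The main tool is a monotonicity formula for the entropy of the holonomy of a line bundle.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the normalized K\"ahler-Ricci flow on a Fano manifold $X$ of dimension $n$. Han-Li \cite{HL24} showed that its limit is determined by the minimizer of an algebraic functional $\mathbf{H}^{\rm NA}$, and Blum-Liu-Xu-Zhuang \cite{BLXZ23} constructed this optimal degeneration for all $\mathbb{Q}$-Fano varieties. The minimum $h(X)$ of the functional is a form of Perelman's entropy: by Dervan-Sz\'ekelyhidi \cite{DeS20}, the $\mu$-functional increases along the flow to
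\begin{equation}\label{eq-muX}
\mu(X):=h(X)+\log\frac{(-K_X)^{n}}{n!}-n .
\end{equation}

The passage from the flow to algebraic geometry in \cite{CW20, CSW18} rests on the partial $C^0$ estimate, which is a uniform positive lower bound for a Bergman kernel. Tian introduced this estimate in \cite{Tia90}. It was proved for non-collapsed K\"ahler-Einstein metrics by Donaldson-Sun \cite{DoS14}, along continuity paths in \cite{CDS15, Tia15, Sze16}, along the K\"ahler-Ricci flow by Chen-Wang \cite{CW20}, and under a lower Ricci bound by Liu-Sz\'ekelyhidi \cite{LS22}. See \cite{Zha19, GSS26, HZ26} for later developments. These proofs construct sections on tangent cones of limit spaces, so their constants come from compactness in a fixed dimension. Explicit estimates are available under further curvature assumptions (see \cite{Wan21, Tes26}).

On the other hand, neither the entropy nor the normalized Bergman kernel changes when a flat factor $\mathbb{C}^N$ is added. This suggests that the two are related more directly.

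\begin{ques}\label{ques}
Does the entropy alone control the Bergman kernel, with no reference to the curvature or to the dimension?
\end{ques}

In this paper we answer Question \ref{ques} affirmatively. In fact the entropy computes the Bergman kernel at all but boundedly many scales.

By a \emph{polarized flow} we mean a smooth family of K\"ahler metrics $(\omega_t)_{t\in[-1,0]}$ on a compact connected complex $n$-fold $X$, together with a Hermitian holomorphic line bundle $(L,h)$ of curvature $\omega_0\in 2\pi c_1(L)$, such that
\begin{equation}\label{eq-flow}
\partial_t\omega_t=-\Ric(\omega_t)+\chi
\end{equation}
for a fixed smooth closed $(1,1)$-form $\chi\ge 0$. There are two main examples:
\begin{enumerate}
\item The K\"ahler-Ricci flow, where $\chi=0$.
\item A polarized metric with $\Ric(\omega)\ge\lambda\omega$ and $\lambda>-1$. Here $\chi=\Ric(\omega)-\lambda\omega$ and $\omega_t=(1-\lambda t)\omega$.
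\end{enumerate}
For $x\in X$ and $\tau\in(0,1]$, let $\nu_{x,\tau}$ be the conjugate heat kernel measure based at $(x,0)$ and evaluated at time $-\tau$. Let $\cN_x(\tau)\le 0$ be its Nash entropy, which is non-increasing in $\tau$ (see section \ref{sec-entropy}).

To measure sections of $L^k$ we use the geometric mean of the volume forms over the time interval $[-1/k,0]$:
\begin{equation}\label{eq-Bk}
dm_k=\Big(\frac{k}{2\pi}\Big)^n\exp\Big(k\int_{-1/k}^0\log\frac{\omega_t^n}{\omega_0^n}\,dt\Big)\frac{\omega_0^n}{n!},
\qquad
B_k(x)=\sup_{s}\frac{|s(x)|^2_{h^k}}{\int_X|s|^2_{h^k}\,dm_k},
\end{equation}
where $s$ ranges over the non-zero elements of $H^0(X,L^k)$. If $B_k(x)>0$ and $s$ is a section of unit norm that attains the supremum, then $\beta_{x,k}=|s|^2_{h^k}dm_k$ is the \emph{Berezin measure} at $x$. If all sections vanish at $x$, we set $B_k(x)=0$ and $\beta_{x,k}=0$. We compare the two kernels by means of
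\begin{equation}\label{eq-defect}
\fd_k(x)=\Big(1-e^{\cN_x(1/k)}B_k(x)\Big)+\int_X\Big(\sqrt{\frac{d\beta_{x,k}}{d\nu_{x,1/k}}}-1\Big)^2d\nu_{x,1/k}.
\end{equation}

\begin{thm}\label{thm-main}
There is an absolute constant $C_*\ge 1$ such that the following holds for any polarized flow, of any dimension, and any $x\in X$.
\begin{enumerate}
\item For all $k\ge 1$ we have $B_k(x)\le e^{-\cN_x(1/k)}$. So both terms in \eqref{eq-defect} are non-negative.
\item Let $\kappa\ge 2$ be an integer with $\cN_x(2/\kappa)\ge -Y$. Then there is an integer $p$ with $1\le p\le C_*e^{Y}$ such that for every positive multiple $m$ of $p$,
\begin{equation}\label{eq-main}
\fd_{m\kappa}(x)\le C_*e^{6Y}m^3\big(\cN_x(1/\kappa)-\cN_x(2/\kappa)\big).
\end{equation}
\end{enumerate}
\end{thm}

The right side of \eqref{eq-main} telescopes when $\kappa$ runs over the powers of $2$. So we immediately get:

\begin{cor}\label{cor-sum}
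Assume $\cN_x(1)\ge -Y$, and let $m_Y$ be the least common multiple of the positive integers up to $C_*e^Y$. Then
\[
\sum_{i\ge 1}\fd_{2^im_Y}(x)\le C_*e^{6Y}m_Y^3\,Y .
\]
\end{cor}

In particular $B_k(x)\ge 1-\epsilon$ for all $k=2^im_Y$, with a number of exceptions bounded in terms of $Y$ and $\epsilon$. Donaldson-Sun \cite{DoS14} conjectured a uniform lower bound of this kind without exceptional scales, and S. Zhou \cite{Zho21} disproved it. Corollary \ref{cor-sum} shows that at each point it can fail only boundedly often along this sequence.

Theorem \ref{thm-main} only uses the entropy at one point. With a bound for Perelman's $\mu$-functional, we also control the exceptional scales.

\begin{thm}[Dimension-free partial $C^0$ estimate]\label{thm-C0}
For each $Y\ge0$ there is a positive integer $k_Y\le\exp(Ce^{10Y})$, where $C$ is an absolute constant, with the following property. For any polarized flow with $\mu(g_{-1},1)\ge -Y$, of any dimension, and any positive multiple $k$ of $k_Y$, we have
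\[
c_Y:=(2e^{Y})^{-k_Y}\le B_k\le e^Y\qquad\text{on } X.
\]
In particular $L^{k_Y}$ is base point free.
\end{thm}

Let $\rho_k(\omega_0)$ be the usual normalized Bergman kernel, defined as in \eqref{eq-Bk} but with the measure $(k/2\pi)^n\omega_0^n/n!$.

\begin{cor}\label{cor-app}
\begin{enumerate}
\item Let $\omega\in2\pi c_1(L)$ satisfy $\Ric(\omega)\ge0$, and assume that the constant flow $\omega_t=\omega$ has $\mu(g,1)\ge-Y$. Then for each positive multiple $k$ of $k_Y$ we have $c_Y\le\rho_k(\omega)\le e^Y$, and
\[
c_Y\,\frac{k^nL^n}{n!}\le h^0(X,L^k)\le e^Y\,\frac{k^nL^n}{n!}.
\]
\item Let $X$ be a Fano manifold and set $Y=1-\mu(X)$, with $\mu(X)$ as in \eqref{eq-muX}. Along any normalized K\"ahler-Ricci flow $\omega(s)\in 2\pi c_1(X)$, for all large $s$ and all positive multiples $k$ of $k_Y$ we have $\rho_k(\omega(s))\ge c_Y/2$.
\end{enumerate}
\end{cor}

We now explain the method. The conjugate heat kernel defines a Hermitian metric on $L$ whose curvature is, up to a factor, the $(1,1)$-part of Perelman's soliton tensor. At a scale where the entropy is almost constant, the relevant power of $L$ is therefore almost flat in $L^2$. Soliton potentials were used as weights in H\"ormander's estimate on limit spaces by Hallgren-Zhang \cite{HZ26}. Here we work on the flow itself, and we evolve the metric by the Hermitian Yang-Mills flow of \cite{Don85} (section \ref{sec-metric}).

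An almost flat bundle may still have holonomy. As in \cite{DoS14}, we remove it by passing to a power. The new point is that this power is bounded by the entropy, with no use of limit spaces:

\begin{thm}[see Theorem \ref{thm-holonomy}]
Let $\cL$ be a Hermitian line bundle that evolves by the Yang-Mills flow. Suppose that at some scale the entropy is at least $-Y$ and almost constant, and that the curvature of $\cL$ is small in $L^2$. Then $\cL^p$ has an almost parallel section of almost unit length for some $1\le p\le Ce^Y$.
\end{thm}

This is an analytic counterpart of the fact that the fundamental group of the link of a Ricci-flat cone has order at most the inverse of the volume density. To prove it, we consider the holonomy of a Brownian path conditioned on its endpoint. We show that its entropy can grow only by as much as Perelman's entropy drops, up to a curvature term (Proposition \ref{prop-mono}). H\"ormander's estimate then turns an almost parallel section into a peak section (section \ref{sec-compare}).

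We treat only smooth compact flows, and we do not expect the values of $k_Y$ and $c_Y$ to be optimal. The following table lists the objects that Theorem \ref{thm-main} matches.

\renewcommand{\arraystretch}{1.4}
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & Heat kernel & Bergman kernel\\ \hline
Scale & $\tau$ & $1/k$\\ \hline
Probability measure & $\nu_{x,\tau}$ & $\beta_{x,k}$\\ \hline
Inverse density & $e^{-\cN_x(\tau)}$ & $B_k(x)$\\ \hline
Change of scale & \eqref{eq-dW} & \eqref{eq-power}\\ \hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Some notations}

The letter $C$ denotes absolute constants, which may change from line to line. Let $g=g_t$ be the Riemannian metric of $\omega_t$, let $\Delta$ be the Riemannian Laplacian, and set
\[
dV=\frac{\omega_t^n}{n!},\qquad \tau=-t,\qquad \Box=\partial_t-\tfrac12\Delta .
\]
We identify a real $(1,1)$-form $\alpha$ with the symmetric tensor $\alpha(\cdot,J\cdot)$. Then $\ddb u$ is the $J$-invariant part of $\nabla^2u$, and $\tr_\omega\ddb u=\frac12\Delta u$. Indices refer to a real orthonormal frame, and $|T|^2=\sum T_{ij}^2$ for any $2$-tensor $T$. Set
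\[
S=\Ric-\chi,\qquad R=\tr_\omega S .
\]
Then $\partial_\tau g=S$ and $\partial_\tau dV=R\,dV$. Since the form $S$ is closed, the symmetric tensor $S$ satisfies $\dv S=\nabla R$.

\subsection{Entropy of conjugate heat kernels}\label{sec-entropy}

Fix $x\in X$, which we will mostly drop from the notation. The probability measures $d\nu_\tau=(2\pi\tau)^{-n}e^{-f}dV$ are characterized by $u(x,0)=\int u\,d\nu_\tau$ for all solutions of $\Box u=0$ on $X\times[-\tau,0]$. The function $f$ is smooth for $\tau>0$ and satisfies
\begin{equation}\label{eq-f}
\partial_\tau f=\tfrac12\Delta f-\tfrac12|\nabla f|^2+R-\frac n\tau .
\end{equation}
We write $\|\cdot\|_\tau$ for the norm of $L^2(\nu_\tau)$ at time $-\tau$. Set
\[
\Delta_f=\Delta-\nabla_{\nabla f},\qquad (\dv_fT)_i=\nabla_jT_{ji}-\nabla_jf\,T_{ji},\qquad D=\partial_\tau+\tfrac12\nabla_{\nabla f}.
\]
For any smooth function $G$ we then have
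\begin{equation}\label{eq-ddtau}
\frac{d}{d\tau}\int G\,d\nu_\tau=-\int\Box G\,d\nu_\tau=\int DG\,d\nu_\tau .
\end{equation}

Following Perelman \cite{Per02}, define
\[
E=S+\nabla^2f-\frac g\tau,\qquad w=\tau\Big(\Delta f-\tfrac12|\nabla f|^2+R\Big)+f-2n .
\]
From $\dv S=\nabla R$ and $\dv\nabla^2f=\nabla\Delta f+\Ric(\nabla f)$ we get
\begin{equation}\label{eq-dw}
\nabla w=\tau\big(\dv_fE-\chi(\nabla f)\big).
\end{equation}
The pointed Nash entropy and the pointed $\cW$-entropy (see \cite{HN14, Bam20}) are
\[
\cN(\tau)=\int f\,d\nu_\tau-n,\qquad
\cW(\tau)=\int w\,d\nu_\tau=\int\Big(\tau\big(\tfrac12|\nabla f|^2+R\big)+f-2n\Big)d\nu_\tau .
\]
By \eqref{eq-f} and \eqref{eq-ddtau} we have $(\tau\cN)'=\cW$. By the short time asymptotics of the heat kernel, $\cN(\tau)\to0$ as $\tau\to0$.

Perelman's monotonicity formula was extended to \eqref{eq-flow} in \cite[section 2]{CS16}, whose time variable is half of ours (see \cite{Ni04} for the static case). It reads
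\begin{equation}\label{eq-dW}
\cW'(\tau)=-\frac\tau2Q(\tau),\qquad Q(\tau):=\int\big(|E|^2+\chi(\nabla f,\nabla f)\big)\,d\nu_\tau .
\end{equation}
Hence $\cW(\tau)\to0$ as $\tau\to0$, and $\cW\le\cN\le0$. The failure of self-similarity at scale $a$ is measured by
\begin{equation}\label{eq-delta}
\delta(a):=\cN(a)-\cW(a)=-a\cN'(a)=\frac1{2a}\int_0^a\tau^2Q(\tau)\,d\tau .
\end{equation}
Since $\tau\delta(\tau)$ is non-decreasing, for $m\ge 1$ and $a\le 1/2$ we have
\begin{equation}\label{eq-deltacomp}
\delta(a/m)\le m\,\delta(a),\qquad
\cN(a)-\cN(2a)=\int_a^{2a}\frac{\tau\delta(\tau)}{\tau^2}d\tau\ge\frac{\delta(a)}2 .
\end{equation}

Finally, $\mu(g_t,\tau)$ denotes the infimum of the last integral in the definition of $\cW$ over all probability measures $(2\pi\tau)^{-n}e^{-f}dV$ on $(X,g_t)$. One may allow any density whose square root is Lipschitz. The function $\tau\mapsto\mu(g_{-\tau},\tau)$ is non-increasing by \cite[section 2]{CS16}. So
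\begin{equation}\label{eq-mu}
\cN_x(\tau)\ge\cW_x(\tau)\ge\mu(g_{-\tau},\tau)\ge\mu(g_{-1},1)\qquad\text{for all } x\in X,\ \tau\in(0,1].
\end{equation}

\subsection{Line bundles along the Yang-Mills flow}\label{sec-YM}

Let $\cL$ be a smooth Hermitian line bundle on $X\times[-a,0]$ with a unitary connection. Write its spatial curvature as $[\nabla_i,\nabla_j]=\sqrt{-1}F_{ij}$. We say that $\cL$ \emph{evolves by the Yang-Mills flow} if
\begin{equation}\label{eq-YM}
[\nabla_t,\nabla_i]=\tfrac{\sqrt{-1}}2\,\nabla_jF_{ji}.
\end{equation}
We assume this for the rest of the subsection. The same then holds for all powers $\cL^p$. The operators $\Box$, $D$ and $\Delta_f$ act on sections through the connection.

Let $P$ be the unit circle bundle of $\cL$, and let $dz$ be the invariant probability measure on its fibres. A section $\zeta$ of $\cL^p$ corresponds to the function $\hat\zeta(z)=\la\zeta,z^p\ra$ on $P$, and covariant derivatives correspond to horizontal derivatives. Let $Z$ be the vertical vector field with $Z\hat\zeta=\sqrt{-1}p\,\hat\zeta$. On functions on $P$, the symbol $\nabla$ always denotes the horizontal derivative, so that $[\nabla_i,\nabla_j]=F_{ij}Z$ and $[\nabla_i,Z]=0$. Commuting derivatives gives, for any function $\ell$ on $P$,
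\begin{equation}\label{eq-comm}
\Delta_f\nabla_i\ell=\nabla_i\Delta_f\ell+(\Ric+\nabla^2f)_{ij}\nabla_j\ell+2F_{ji}\nabla_jZ\ell+(\dv_fF)_i\,Z\ell .
\end{equation}
The same identity holds with $f$ replaced by $0$.

The next lemma is an application of Bernstein's method. It needs only the $L^2$ norm of the curvature.

\begin{lem}\label{lem-Bern}
Let $0<b\le a$. Let $\zeta$ be a section of $\cL$ with $\Box\zeta=0$ on $X\times[-b,0]$ and $|\zeta|\le1$ at time $-b$. Then
\[
0\le\|\zeta\|_b^2-|\zeta(x,0)|^2\le 2b\|\nabla\zeta\|_b^2+21\,b\int_0^b\|F\|_\tau^2\,d\tau .
\]
\end{lem}
\begin{proof}
We have $\Box|\zeta|^2=-|\nabla\zeta|^2$. So $|\zeta|\le1$ at all times, and by \eqref{eq-ddtau} the middle term equals $\int_0^b\|\nabla\zeta\|_\tau^2d\tau$.

Next we compute $\Box|\nabla\zeta|^2$ using \eqref{eq-comm} with $f=0$. The term containing $\nabla_jF_{ji}$ cancels against \eqref{eq-YM}, and the Ricci term combines with $\partial_tg=-S$ to give $-\chi(\nabla\zeta,\nabla\zeta)\le 0$. Thus
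\[
\Box|\nabla\zeta|^2\le-|\nabla^2\zeta|^2+2|F||\nabla\zeta|^2 .
\]
For $G=(8+|\zeta|^2)|\nabla\zeta|^2$ we obtain
\begin{align*}
\Box G&\le-|\nabla\zeta|^4-8|\nabla^2\zeta|^2+18|F||\nabla\zeta|^2+4|\nabla\zeta|^2|\nabla^2\zeta|\\
&\le-\tfrac12|\nabla\zeta|^4+18|F||\nabla\zeta|^2\le162|F|^2 .
\end{align*}
By \eqref{eq-ddtau}, $8\|\nabla\zeta\|_\tau^2\le9\|\nabla\zeta\|_b^2+162\int_0^b\|F\|^2_{\tau'}d\tau'$ for all $\tau\le b$. Now integrate in $\tau$.
\end{proof}

Fix a unit vector $\mathbf{e}\in\cL_{(x,0)}$. For $p\in\mathbb{Z}$, let $\sigma_p$ be the section of $\cL^p$ over $X\times[-a,0)$ such that
\begin{equation}\label{eq-sigma}
\la\zeta(x,0),\mathbf{e}^p\ra=\int\la\zeta,\sigma_p\ra\,d\nu_\tau
\end{equation}
for every section $\zeta$ of $\cL^p$ with $\Box\zeta=0$ on $X\times[-\tau,0]$. In other words, $\sigma_p$ is the conjugate heat kernel of $\cL^p$ divided by the scalar one. In particular it is smooth, and $\sigma_0=1$.

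\begin{lem}\label{lem-sigma}
\begin{enumerate}
\item For each $(y,t)\in X\times[-a,0)$ there is a probability measure $\pi$ on the circle $P_{(y,t)}$ such that $\sigma_p(y,t)=\int z^p\,d\pi(z)$ for all $p$. In particular $|\sigma_p|\le1$.
\item We have $D\sigma_p=\frac12\Delta_f\sigma_p$ and $\frac d{d\tau}\|\sigma_p\|_\tau^2=-\|\nabla\sigma_p\|_\tau^2$. Moreover $\|\sigma_p\|_\tau\to1$ as $\tau\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G=\sum_p\hat\zeta_p\ge0$ be a finite sum at time $t=-\tau$. Evolve each $\zeta_p$ by the heat equation. Then $G$ solves the horizontal heat equation on $P$, so it stays non-negative by the maximum principle. Evaluating at $\mathbf e$ gives $\int\sum_p\la\zeta_p,\sigma_p\ra d\nu_\tau\ge0$. We may multiply the initial data by any non-negative function on $X$, so $\sum_p\la\zeta_p,\sigma_p\ra\ge0$ at each $(y,t)$. This defines a positive functional on the trigonometric polynomials on $P_{(y,t)}$ that sends $1$ to $1$. Herglotz's theorem gives $\pi$.

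If $\Box\zeta=0$, then $D\zeta=-\frac12\Delta_f\zeta$. Differentiate \eqref{eq-sigma} using \eqref{eq-ddtau}. Since $\Delta_f$ is self-adjoint in $L^2(\nu_\tau)$ and the initial value of $\zeta$ is arbitrary, we get the equation for $\sigma_p$. The formula for $\frac{d}{d\tau}\|\sigma_p\|_\tau^2$ follows from it. Finally, choose a solution $\zeta$ on a short time interval with $\zeta(x,0)\ne0$. Then $|\zeta(x,0)|\le\|\zeta\|_\tau\|\sigma_p\|_\tau$ and $\|\zeta\|_\tau\to|\zeta(x,0)|$, so $\|\sigma_p\|_\tau\to1$.
\end{proof}

The measure $\pi$ is the law of the parallel transport of $\mathbf e$ along a Brownian bridge, but we will not need this interpretation.

\section{Hermitian metrics defined by heat kernels}\label{sec-metric}

For $\tau\in(0,1]$ set
\[
v_\tau=\log\frac{\omega_{-\tau}^n}{\omega_0^n},\qquad \bar v_\tau=\frac1\tau\int_0^\tau v_{\tau'}\,d\tau',\qquad \psi=\tau(v_\tau-\bar v_\tau-f).
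\]
Then $\partial_\tau v_\tau=R$. If $S_0$ denotes the form $S$ at time $0$, then at time $-\tau$ we have
\begin{equation}\label{eq-potential}
S=S_0-\ddb v_\tau,\qquad \omega_{-\tau}=\omega_0+\tau S_0-\tau\ddb\bar v_\tau .
\end{equation}

\begin{lem}\label{lem-psi}
Let $\theta=\omega_0+\ddb\psi$ be the curvature of the metric $he^{-\psi}$ on $L$.
\begin{enumerate}
\item $\theta$ is the $J$-invariant part of $-\tau E$.
\item $\partial_t\psi=\tr_{\omega_t}\theta+w$.
\item At $\tau=1/k$ we have $e^{-k\psi}d\nu_\tau=dm_k$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq-potential}, $\theta=\omega_{-\tau}-\tau(S+\ddb f)$. This is the first statement, and it gives $\tr_{\omega_t}\theta=n-\tau(R+\frac12\Delta f)$. By \eqref{eq-f},
\[
\partial_t\psi=-\tau R+f+\tau\partial_\tau f=f+\frac\tau2\big(\Delta f-|\nabla f|^2\big)-n .
\]
The difference of the last two expressions is $w$. For the third statement, note that $d\nu_\tau=(2\pi\tau)^{-n}e^{-f+v_\tau}\omega_0^n/n!$ and $dm_k=(k/2\pi)^ne^{\bar v_{1/k}}\omega_0^n/n!$.
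\end{proof}

The metric $he^{-\psi}$ need not extend smoothly to $t=0$, and it does not solve the Yang-Mills flow. So for $a\in(0,1]$ we let $\varphi^a$ be the smooth solution on $X\times[-a,0]$ of the linear equation
\begin{equation}\label{eq-HYM}
\partial_t\varphi^a=\tr_{\omega_t}\alpha^a,\qquad \alpha^a:=\omega_0+\ddb\varphi^a,\qquad \varphi^a|_{t=-a}=\psi|_{t=-a}.
\end{equation}

\begin{prop}\label{prop-phi}
Set $U=\varphi^a-\psi$. Then $\varphi^a(x,0)=-a\cN(a)$, and
\[
\sup_{0<\tau\le a}\|\nabla U\|_\tau^2\le4a\delta(a),\qquad \int_0^a\|\alpha^a\|_\tau^2\,d\tau\le20\,a\delta(a).
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem-psi} we have $\Box U=-w$, and $U=0$ at time $-a$. So $\int U\,d\nu_\tau=-\int_\tau^a\cW$, which tends to $-a\cN(a)$ as $\tau\to0$. Also $\int\psi\,d\nu_\tau\to0$, because $\tau\int f\,d\nu_\tau=\tau(\cN+n)$. This gives the value of $\varphi^a(x,0)$.

Next use Bochner's formula and \eqref{eq-dw}, and integrate by parts:
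\begin{align*}
\frac d{dt}\|\nabla U\|_\tau^2
&=-\int\big(|\nabla^2U|^2+\chi(\nabla U,\nabla U)\big)d\nu_\tau-2\int\la\nabla U,\nabla w\ra d\nu_\tau\\
&=-\int\big(|\nabla^2U|^2+\chi(\nabla U,\nabla U)\big)d\nu_\tau+2\tau\int\big(\la E,\nabla^2U\ra+\chi(\nabla f,\nabla U)\big)d\nu_\tau\\
&\le-\tfrac12\|\nabla^2U\|_\tau^2+2\tau^2Q .
\end{align*}
By \eqref{eq-delta} we get $\|\nabla U\|_\tau^2\le4a\delta(a)$ and $\int_0^a\|\nabla^2U\|_\tau^2d\tau\le8a\delta(a)$. Finally $\alpha^a=\theta+\ddb U$, so that $\|\alpha^a\|_\tau^2\le2\tau^2Q+2\|\nabla^2U\|_\tau^2$. Integrating this gives the last estimate.
\end{proof}

Denote by $L^k_a$ the bundle $L^k$ on $X\times[-a,0]$ with the metric $h^ke^{-k\varphi^a}$. We give it the Chern connection on each time slice, and the time derivative $\nabla_t=\partial_t-\frac k2\partial_t\varphi^a$.

\begin{lem}\label{lem-YM}
The bundle $L^k_a$ evolves by the Yang-Mills flow, with $F=-k\alpha^a$. Every $s\in H^0(X,L^k)$, regarded as a section independent of time, satisfies $\Box s=0$.
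\end{lem}
\begin{proof}
Take a local holomorphic frame of $L^k$, write its squared length as $e^{-\Psi}$, and rescale it to unit length. In the rescaled frame the connection form is $A=-\frac12(\partial-\bar\partial)\Psi$, with no $dt$ component. So the spatial curvature is $\partial\bar\partial\Psi=-\sqrt{-1}k\alpha^a$, and
\[
\partial_tA=-\frac k2(\partial-\bar\partial)\tr_\omega\alpha^a .
\]
A closed $(1,1)$-form $\alpha$, viewed as a $2$-form, satisfies the K\"ahler identity $\nabla_j\alpha_{j\,\cdot}=-\sqrt{-1}(\partial-\bar\partial)\tr_\omega\alpha$. This gives \eqref{eq-YM}. For holomorphic $s$, the Bochner-Kodaira formula gives $\Delta s=-k(\tr_\omega\alpha^a)s$, and this equals $2\nabla_ts$ by \eqref{eq-HYM}.
\end{proof}

\section{Entropy and holonomy}\label{sec-holonomy}

In this section $\cL$ is any Hermitian line bundle on $X\times[-a,0]$ that evolves by the Yang-Mills flow. We use the notations of section \ref{sec-YM}.

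\subsection{A monotonicity formula on the circle bundle}

Fix an integer $M\ge2$. Set $c_0=1$ and $c_p=(1-\frac1M)(1-\frac{|p|}M)$ for $0<|p|<M$, and let
\[
u_0(\vartheta)=\sum_{|p|<M}c_pe^{\sqrt{-1}p\vartheta}.
\]
This is a slight modification of the Fej\'er kernel. By Lemma \ref{lem-Fejer}, there is an absolute constant $C_1>0$ such that
\begin{equation}\label{eq-u0}
\frac1M\le u_0\le M,\qquad \int\frac{(u_0')^2}{u_0}\frac{d\vartheta}{2\pi}\le4M^2,\qquad \int u_0\log u_0\frac{d\vartheta}{2\pi}\ge\log M-C_1 .
\end{equation}
Consider the function $u=\sum_{|p|<M}c_p\hat\sigma_p$ on $P$. By Lemma \ref{lem-sigma}, it satisfies $Du=\frac12\Delta_fu$, and on each fibre it is an average of rotations of $u_0$. The function $(r,r')\mapsto r'^2/r$ is convex for $r>0$. So on each fibre
\begin{equation}\label{eq-u}
\frac1M\le u\le M,\qquad\int u\,dz=1,\qquad\int\frac{(Zu)^2}u\,dz\le4M^2 .
\end{equation}
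Write $\int_P$ for the integral with respect to $dz\,d\nu_\tau$, and define
\[
\Ent(\tau)=\int_Pu\log u,\qquad I(\tau)=\int_P\frac{|\nabla u|^2}u .
\]

The computation below uses a horizontal Bochner formula, of the kind studied for fixed Yang-Mills connections in \cite{BG17}. What matters for us is that its error term is exactly the derivative of Perelman's entropy.

\begin{prop}\label{prop-mono}
We have $\Ent'=-\frac12I$ and
\begin{equation}\label{eq-dI}
I'+\frac2\tau I\le Q+4M^2\|F\|_\tau^2 .
\end{equation}
As a consequence,
\begin{equation}\label{eq-mono}
\frac d{d\tau}\Big(\Ent-\frac\tau2I-\cW\Big)\ge-2M^2\tau\|F\|_\tau^2 .
\end{equation}
\end{prop}
\begin{proof}
Set $\ell=\log u$ and $\mathcal D=D-\frac12\Delta_f$, so that $\mathcal D\ell=\frac12|\nabla\ell|^2$. Horizontal lifts preserve $dz$. So \eqref{eq-ddtau} and integration by parts are valid on $P$, and for any function $G$ on $P$,
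\begin{equation}\label{eq-uG}
\frac d{d\tau}\int_PuG=\int_Pu\big(DG+\tfrac12\Delta_fG\big)=\int_Pu\big(\mathcal DG-\la\nabla\ell,\nabla G\ra\big).
\end{equation}
Taking $G=\ell$ gives $\Ent'=-\frac12I$.

Now take $G=|\nabla\ell|^2$. The Lie derivative of $g$ along $\partial_\tau+\frac12\nabla f$ is $S+\nabla^2f=E+g/\tau$. By \eqref{eq-YM}, the contraction of the space-time curvature with this vector field is $-\frac12\dv_fF$. Hence
\[
DG=2\la\nabla\ell,\nabla D\ell\ra-\Big(E+\frac g\tau\Big)(\nabla\ell,\nabla\ell)-(\dv_fF)_i\,\nabla_i\ell\,Z\ell .
\]
We subtract $\frac12\Delta_fG=|\nabla^2\ell|^2+\la\nabla\ell,\Delta_f\nabla\ell\ra$. Using \eqref{eq-comm} and $\Ric+\nabla^2f=E+g/\tau+\chi$, we get
\begin{align*}
\mathcal DG={}&2\la\nabla\ell,\nabla\mathcal D\ell\ra-|\nabla^2\ell|^2-\Big(2E+\frac{2g}\tau+\chi\Big)(\nabla\ell,\nabla\ell)\\
&-2F_{ji}\nabla_jZ\ell\,\nabla_i\ell-2(\dv_fF)_i\,\nabla_i\ell\,Z\ell .
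\end{align*}
The first term equals $\la\nabla\ell,\nabla G\ra$, so it cancels in \eqref{eq-uG}. We integrate the last term by parts. Since $F$ is antisymmetric, $F_{ji}\nabla_j\ell\,\nabla_i\ell=0$ and $F_{ji}\nabla_j\nabla_i\ell=\frac12|F|^2Z\ell$. So
\[
-2\int_Pu\,(\dv_fF)_i\nabla_i\ell\,Z\ell=\int_Pu\,|F|^2(Z\ell)^2+2\int_Pu\,F_{ji}\nabla_jZ\ell\,\nabla_i\ell .
\]
The two terms containing $\nabla Z\ell$ cancel, and we arrive at
\begin{equation}\label{eq-dIexact}
I'+\frac2\tau I=-\int_Pu\Big(|\nabla^2\ell|^2+(2E+\chi)(\nabla\ell,\nabla\ell)\Big)+\int_P|F|^2\frac{(Zu)^2}u .
\end{equation}

Let $\Gamma=\int u\,\nabla\ell\otimes\nabla\ell\,dz$, which is a symmetric tensor on $X$. Differentiating $\int u\,dz=1$ twice gives $\int u\,\nabla^2\ell\,dz=-\Gamma$. By Jensen's inequality for the probability measure $u\,dz$, we have $\int u|\nabla^2\ell|^2dz\ge|\Gamma|^2$. So the first term on the right of \eqref{eq-dIexact} is at most
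\[
\int\big(-|\Gamma|^2-2\la E,\Gamma\ra\big)d\nu_\tau\le\|E\|_\tau^2\le Q .
\]
Together with \eqref{eq-u}, this proves \eqref{eq-dI}. By \eqref{eq-dW}, the left side of \eqref{eq-mono} equals $-\frac\tau2\big(I'+\frac2\tau I-Q\big)$, so \eqref{eq-mono} follows.
\end{proof}

\subsection{Almost parallel sections}

\begin{thm}\label{thm-holonomy}
Set
\[
\epsilon=\delta(a)+a\int_0^a\|F\|_\tau^2\,d\tau,\qquad M=\big\lceil e^{C_1+2-\cW(a)}\big\rceil .
\]
There is an integer $p$ with $1\le p<M$ such that for all $\tau\in(0,a]$,
\[
1-\|\sigma_p\|_\tau^2\le74M^6\epsilon,\qquad \tau^2\|\nabla\sigma_p\|_\tau^2\le8M^5a\epsilon .
\]
\end{thm}
\begin{proof}
{\it Step 1:} We determine the behavior as $\tau\to0$. By \eqref{eq-u} and Parseval's identity,
\begin{equation}\label{eq-Pars}
\frac1M\sum_pc_p^2\|\nabla\sigma_p\|_\tau^2\le I(\tau)\le M\sum_pc_p^2\|\nabla\sigma_p\|_\tau^2 .
\end{equation}
By Lemma \ref{lem-sigma}, the right side is integrable on $(0,a)$. So $\tau I(\tau)\to0$ along some sequence $\tau\to0$.

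Also $|\sigma_1|\le 1$ and $\|\sigma_1\|_\tau\to1$. At a point where $|\sigma_1|$ is close to $1$, the measure $\pi$ is weakly close to a Dirac mass, so $u$ is uniformly close to a rotation of $u_0$ on that fibre. Since $u$ takes values in $[1/M,M]$, we conclude from \eqref{eq-u0} that
\[
\lim_{\tau\to0}\Ent(\tau)=\int u_0\log u_0\frac{d\vartheta}{2\pi}\ge\log M-C_1 .
\]

{\it Step 2:} We prove the gradient bound for all $1\le p<M$. Multiply \eqref{eq-dI} by $\tau^2$ and integrate, starting from the sequence found in Step 1. By \eqref{eq-delta},
\[
\tau^2I(\tau)\le2a\delta(a)+4M^2a^2\int_0^a\|F\|_{\tau'}^2d\tau'\le4M^2a\epsilon .
\]
The indices $p$ and $-p$ contribute equally to \eqref{eq-Pars}, and $c_p\ge\frac1{2M}$. So $\|\nabla\sigma_p\|_\tau^2\le2M^3I(\tau)$, which gives the bound.

{\it Step 3:} We find $p$ for which $\sigma_p$ is not too small. If $2M^2\epsilon>1$, the theorem holds with $p=1$. Otherwise we integrate \eqref{eq-mono} to get
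\[
\Ent(a)\ge\log M-C_1+\cW(a)-2M^2\epsilon\ge1 .
\]
On the other hand, by Jensen's inequality,
\[
\Ent(a)\le\log\int_Pu^2=\log\Big(1+2\sum_{p=1}^{M-1}c_p^2\|\sigma_p\|_a^2\Big).
\]
So $\|\sigma_p\|_a^2\ge\frac1{2M}$ for some $1\le p<M$.

{\it Step 4:} We improve this lower bound. Let $\zeta$ solve the heat equation on $\cL^p$ with $\zeta=\sigma_p$ at time $-a$. By \eqref{eq-sigma}, $|\zeta(x,0)|=\|\sigma_p\|_a^2$. The curvature of $\cL^p$ is $pF$, so Lemma \ref{lem-Bern} and Step 2 give
\[
\|\sigma_p\|_a^2-\|\sigma_p\|_a^4\le16M^5\epsilon+21p^2\epsilon\le37M^5\epsilon .
\]
By Step 3, $1-\|\sigma_p\|_a^2\le74M^6\epsilon$. Since $\|\sigma_p\|_\tau$ is non-increasing in $\tau$, the same bound holds for all $\tau\le a$.
\end{proof}

\section{Comparison of the two kernels}\label{sec-compare}

We prove Theorem \ref{thm-main} in this section. Fix $k\ge1$, set $b=1/k$, and consider the bundle $L^k_b$. At time $-b$ its metric is $h^ke^{-k\psi}$. So by Lemma \ref{lem-psi},
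\[
\|\zeta\|_b^2=\int_X|\zeta|^2_{h^k}\,dm_k
\]
for every section $\zeta$ of $L^k$. Let $\Pi$ be the orthogonal projection onto $H^0(X,L^k)$ for this norm. Let $\sigma$ be the section $\sigma_1$ of \eqref{eq-sigma} for $\cL=L^k_b$, taken at time $-b$.

By Proposition \ref{prop-phi}, the metric of $L^k_b$ at $(x,0)$ is $e^{\cN(b)}h^k$. By Lemma \ref{lem-YM}, we can apply \eqref{eq-sigma} to any holomorphic section $s$, and we get
\[
e^{\cN(b)}|s(x)|^2_{h^k}=\Big|\int\la s,\Pi\sigma\ra\,d\nu_b\Big|^2 .
\]
This proves the exact formulas
\begin{equation}\label{eq-exact}
e^{\cN(b)}B_k(x)=\|\Pi\sigma\|_b^2,\qquad
\frac{d\beta_{x,k}}{d\nu_b}=\frac{|\Pi\sigma|^2}{\|\Pi\sigma\|_b^2}\quad\text{if }\Pi\sigma\neq0 .
\end{equation}
Since $|\sigma|\le1$, the first statement of Theorem \ref{thm-main} follows. It also follows that $0\le\fd_k\le3$.

\begin{prop}\label{prop-peak}
Let $\zeta$ be a smooth section of $L^k_b$ at time $-b$ with $|\zeta|\le1$. Then
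\[
\fd_k(x)\le C\eta,\qquad\text{where}\quad\eta:=1-\|\zeta\|_b^2+b\|\nabla\zeta\|_b^2+\delta(b).
\]
\end{prop}
\begin{proof}
Since $\fd_k\le3$, we may assume that $\eta$ is smaller than an absolute constant. Extend $\zeta$ by the heat equation. By Proposition \ref{prop-phi}, the curvature of $L^k_b$ satisfies $b\int_0^b\|F\|_\tau^2d\tau\le20\delta(b)$. So Lemma \ref{lem-Bern} gives $|\zeta(x,0)|\ge1-C\eta$. After multiplying $\zeta$ by a constant of modulus one, \eqref{eq-sigma} becomes $\int\la\zeta,\sigma\ra d\nu_b\ge1-C\eta$. Both $\zeta$ and $\sigma$ have norm at most $1$, so
\begin{equation}\label{eq-close}
\|\sigma\|_b\ge1-C\eta,\qquad\|\zeta-\sigma\|_b^2\le C\eta .
\end{equation}

Regard $h^kdm_k$ as a Hermitian metric on $L^k\otimes K_X^{-1}$. By \eqref{eq-potential}, its curvature is
\[
k\omega_0+\Ric(\omega_0)-\ddb\bar v_b=k\omega_{-b}+\chi\ge k\omega_{-b}.
\]
So H\"ormander's estimate for $(n,0)$-forms (see \cite{Dem82}) gives
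\[
\|\zeta-\Pi\zeta\|_b^2\le b\|\bar\partial\zeta\|_b^2\le\eta .
\]
Combining this with \eqref{eq-close}, we get $\|\Pi\sigma-\zeta\|_b^2\le C\eta$ and $\|\Pi\sigma-\sigma\|_b^2\le C\eta$. Therefore
\[
\|\Pi\sigma\|_b^2=\|\sigma\|_b^2-\|\sigma-\Pi\sigma\|_b^2\ge1-C\eta .
\]
By \eqref{eq-exact}, this bounds the first term of $\fd_k$.

For the second term, note that $\big\|1-|\zeta|\big\|_b^2\le1-\|\zeta\|_b^2\le\eta$. Hence $\big\|1-|\Pi\sigma|\big\|_b\le C\sqrt\eta$. Dividing $\Pi\sigma$ by its norm changes it by at most $C\eta$ in $L^2(\nu_b)$. So we can again conclude by \eqref{eq-exact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
It remains to prove the second statement. Set $a=1/\kappa$ and $d=\cN(a)-\cN(2a)$. If $d\ge\frac12$, we can take $p=1$ because $\fd_k\le3$. So assume $d<\frac12$. By \eqref{eq-deltacomp} we have $\delta(a)\le2d<1$, and hence $\cW(a)\ge-Y-1$.

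Apply Theorem \ref{thm-holonomy} to $\cL=L^\kappa_a$. Then $M\le Ce^Y$, and Proposition \ref{prop-phi} gives
\[
\delta(a)\le\epsilon\le21\delta(a)\le42d .
\]
Let $p$ and $\sigma_p$ be as in that theorem. Let $m=rp$ with $r\ge1$, and set $k=m\kappa$ and $b=1/k=a/m$.

The section $\sigma_p^r$ of $L^k_a$ is measured with $h^ke^{-k\varphi^a}$. At time $-b$, multiplication by $e^{-kU/2}$, where $U=\varphi^a-\psi$, is an isometry from $L^k_a$ to $L^k_b$. Under this isometry the two Chern connections differ by $\frac k2(\partial-\bar\partial)U$, which has length $\frac k2|\nabla U|$. So $\zeta=e^{-kU/2}\sigma_p^r$ is a section of $L^k_b$ with $|\zeta|=|\sigma_p|^r\le1$, and
\begin{align*}
1-\|\zeta\|_b^2&\le r\big(1-\|\sigma_p\|_b^2\big)\le74mM^6\epsilon,\\
b\|\nabla\zeta\|_b^2&\le2r^2b\|\nabla\sigma_p\|_b^2+\frac k2\|\nabla U\|_b^2\le16m^3M^5\epsilon+2m\delta(a).
\end{align*}
Moreover $\delta(b)\le m\delta(a)$ by \eqref{eq-deltacomp}. Proposition \ref{prop-peak} now gives $\fd_k(x)\le Cm^3M^6\epsilon\le Ce^{6Y}m^3d$.
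\end{proof}

\section{The partial $C^0$ estimate}

At the exceptional scales we use powers of sections. The next lemma bounds their norms. It adapts to the flow the relation between logarithmic Sobolev inequalities and hypercontractivity for entire functions (see \cite{Car91}).

\begin{lem}\label{lem-power}
If $\mu(g_{-1},1)\ge-Y$, then for all integers $k,r\ge1$ we have
\begin{equation}\label{eq-power}
B_{rk}\ge e^{-(r-1)Y}B_k^{\,r}.
\end{equation}
\end{lem}
\begin{proof}
Let $s\in H^0(X,L^k)$ be non-zero. For $0<\tau\le1/k$ set
\[
\Lambda(\tau)=(2\pi\tau)^{-n}\int_X|s|_{h^k}^{2/(k\tau)}e^{\bar v_\tau}\frac{\omega_0^n}{n!},\qquad
\tilde f=\log\Lambda-\frac1{k\tau}\log|s|^2_{h^k}-\bar v_\tau+v_\tau .
\]
Then $\Lambda(\frac1{rk})=\int|s^r|^2_{h^{rk}}dm_{rk}$, and $d\tilde\nu=(2\pi\tau)^{-n}e^{-\tilde f}dV$ is a probability measure at time $-\tau$. Using $\tau\partial_\tau\bar v_\tau=v_\tau-\bar v_\tau$, we compute
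\[
\frac d{d\tau}\big(\tau\log\Lambda\big)=\int\tilde f\,d\tilde\nu-n .
\]

Away from the zeros of $s$, \eqref{eq-potential} gives $S+\ddb\tilde f=\omega_{-\tau}/\tau$. Taking the trace, we get $\tau(R+\frac12\Delta\tilde f)=n$. Since $k\tau\le1$, the function $e^{-\tilde f}$ is $C^{1,1}$ and its square root is Lipschitz. So $\int\Delta\tilde f\,d\tilde\nu=\int|\nabla\tilde f|^2d\tilde\nu$, and by \eqref{eq-mu}
\[
\int\tilde f\,d\tilde\nu-n=\int\Big(\tau\big(\tfrac12|\nabla\tilde f|^2+R\big)+\tilde f-2n\Big)d\tilde\nu\ge\mu(g_{-\tau},\tau)\ge-Y .
\]
Integrating over $[\frac1{rk},\frac1k]$ gives $\log\Lambda(\frac1{rk})\le r\log\Lambda(\frac1k)+(r-1)Y$. Apply this to a section that attains $B_k(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C0}]
By \eqref{eq-mu}, $\cN_x\ge-Y$ on $(0,1]$ for all $x$. So the upper bound follows from the first part of Theorem \ref{thm-main}.

Let $m_Y$ be as in Corollary \ref{cor-sum}, and set
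\[
q=\lceil2C_*^4Ye^{9Y}\rceil+1,\qquad k_Y=2^qm_Y .
\]
Then $\log k_Y\le Ce^{10Y}$. Let $k=lk_Y$ and $x\in X$. For $\kappa=2^il$ with $1\le i\le q$, the numbers $\cN_x(1/\kappa)-\cN_x(2/\kappa)$ are non-negative and have sum at most $Y$. Choose $\kappa$ for which this number is at most $Y/q$.

By Theorem \ref{thm-main} with $m=p$, we have $\fd_{p\kappa}(x)\le C_*^4e^{9Y}Y/q\le\frac12$. So $B_{p\kappa}(x)\ge\frac12e^{-\cN_x(1/p\kappa)}\ge\frac12$. Since $p$ divides $m_Y$, we can write $k=rp\kappa$ for an integer $r\le k_Y$. Lemma \ref{lem-power} gives
\[
B_k(x)\ge2^{-r}e^{-(r-1)Y}\ge(2e^Y)^{-k_Y}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-app}]
For a constant flow we have $dm_k=(k/2\pi)^n\omega^n/n!$, so $B_k=\rho_k$. The first statement follows because $\int_XB_k\,dm_k=h^0(X,L^k)$ and $\int_Xdm_k=k^nL^n/n!$.

For the second statement, let $\omega(s)$ solve $\partial_s\omega=-\Ric(\omega)+\omega$. For fixed $s$, the metrics
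\[
\omega_t=(1-t)\,\omega\big(s-\log(1-t)\big),\qquad t\in[1-e^s,0],
\]
solve \eqref{eq-flow} with $\chi=0$, and $\omega_0=\omega(s)$ is polarized by $L=-K_X$. Fix $s_0$ and set $T=e^{s-s_0}-1$. For large $s$, the monotonicity and the scale invariance of $\mu$ give
\[
\mu(g_{-1},1)\ge\mu(g_{-T},T)=\mu\Big(g(s_0),\frac T{1+T}\Big).
\]
The right side tends to $\mu(g(s_0),1)$ as $s\to+\infty$. By \cite{DeS20}, $\mu(g(s_0),1)$ tends to $\mu(X)$ as $s_0\to+\infty$. So $\mu(g_{-1},1)\ge\mu(X)-1=-Y$ for all large $s$.

By the maximum principle, $R\ge e^{-s}\min_XR(\omega(0))$ along the flow $\omega_t$. So $R\ge-1$ for large $s$. Then $\bar v_{1/k}\ge-\frac1{2k}$, and Theorem \ref{thm-C0} gives $\rho_k(\omega(s))\ge e^{-1/2}B_k\ge c_Y/2$.
\end{proof}

\appendix

\section{Appendix: Properties of the Fej\'er kernel}

\begin{lem}\label{lem-Fejer}
The function $u_0$ satisfies \eqref{eq-u0}.
\end{lem}
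\begin{proof}
All integrals are with respect to $d\vartheta/2\pi$ on $[-\pi,\pi]$. Let $\gamma=M^{-1/2}\sum_{p=0}^{M-1}e^{\sqrt{-1}p\vartheta}$, and let $\Phi=|\gamma|^2$ be the Fej\'er kernel. Then
\[
u_0=\Big(1-\frac1M\Big)\Phi+\frac1M,\qquad\int\Phi=1,\qquad0\le\frac\Phi M\le\min\Big\{1,\frac{\pi^2}{M^2\vartheta^2}\Big\}.
\]
This gives the pointwise bounds. We also have $(u_0')^2/u_0\le4|\gamma'|^2$ and $\int|\gamma'|^2\le M^2$, which gives the second estimate.

Since $y\log(1/y)\le3y^{2/3}$ for $y\in[0,1]$, we have
\[
\int\Phi\log\frac M\Phi\le3M\int\min\Big\{1,\frac{\pi^2}{M^2\vartheta^2}\Big\}^{2/3}\le C .
\]
Finally, using $u_0\ge\Phi/2$ and $u_0\ge1/M$, we get
\[
\int u_0\log u_0\ge\Big(1-\frac1M\Big)\int\Phi\log\frac\Phi2-\frac{\log M}M\ge\log M-C_1 .\qedhere
\]
\end{proof}

\begin{thebibliography}{BLXZ23}

\bibitem[Bam20]{Bam20} R. Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.

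\bibitem[BG17]{BG17} F. Baudoin, N. Garofalo, Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries, J. Eur. Math. Soc. 19 (2017).

\bibitem[BLXZ23]{BLXZ23} H. Blum, Y. Liu, C. Xu, Z. Zhuang, The existence of the K\"ahler-Ricci soliton degeneration, Forum Math. Pi 11 (2023).

\bibitem[Car91]{Car91} E. Carlen, Some integral identities and inequalities for entire functions and their application to the coherent state transform, J. Funct. Anal. 97 (1991).

\bibitem[CDS15]{CDS15} X. Chen, S. Donaldson, S. Sun, K\"ahler-Einstein metrics on Fano manifolds I--III, J. Amer. Math. Soc. 28 (2015).

\bibitem[CSW18]{CSW18} X. Chen, S. Sun, B. Wang, K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability, Geom. Topol. 22 (2018).

\bibitem[CW20]{CW20} X. Chen, B. Wang, Space of Ricci flows (II), Part B: Weak compactness of the flows, J. Differential Geom. 116 (2020).

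\bibitem[CS16]{CS16} T. Collins, G. Sz\'ekelyhidi, The twisted K\"ahler-Ricci flow, J. Reine Angew. Math. 716 (2016), arXiv:1207.5441.

\bibitem[Dem82]{Dem82} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[DeS20]{DeS20} R. Dervan, G. Sz\'ekelyhidi, The K\"ahler-Ricci flow and optimal degenerations, J. Differential Geom. 116 (2020), arXiv:1612.07299.

\bibitem[Don85]{Don85} S. Donaldson, Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles, Proc. London Math. Soc. 50 (1985).

\bibitem[DoS14]{DoS14} S. Donaldson, S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014).

\bibitem[GSS26]{GSS26} B. Guo, J. Song, J. Sturm, Ricci entropy, RCD structures and K\"ahler spaces, arXiv:2609.28986.

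\bibitem[HZ26]{HZ26} M. Hallgren, J. Zhang, Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations, arXiv:2605.25213.

\bibitem[HL24]{HL24} J. Han, C. Li, Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties, Geom. Topol. 28 (2024).

\bibitem[HN14]{HN14} H.-J. Hein, A. Naber, New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow, Comm. Pure Appl. Math. 67 (2014).

\bibitem[LS22]{LS22} G. Liu, G. Sz\'ekelyhidi, Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, Geom. Funct. Anal. 32 (2022).

\bibitem[Ni04]{Ni04} L. Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).

\bibitem[Per02]{Per02} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem[Sze16]{Sze16} G. Sz\'ekelyhidi, The partial $C^0$-estimate along the continuity method, J. Amer. Math. Soc. 29 (2016).

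\bibitem[Tes26]{Tes26} J. Testorf, Explicit estimates for the Bergman kernel form, arXiv:2608.03493.

\bibitem[Tia90]{Tia90} G. Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, Invent. Math. 101 (1990).

\bibitem[Tia15]{Tia15} G. Tian, K-stability and K\"ahler-Einstein metrics, Comm. Pure Appl. Math. 68 (2015).

\bibitem[Wan21]{Wan21} X. Wang, An explicit estimate of the Bergman kernel for positive line bundles, arXiv:2103.09220.

\bibitem[Zha19]{Zha19} K. Zhang, Some refinements of the partial $C^0$ estimate, arXiv:1911.11328.

\bibitem[Zho21]{Zho21} S. Zhou, The asymptotic behaviour of Bergman kernels, arXiv:2112.08893.

\end{thebibliography}

\end{document}
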